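\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Rr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\title[]{Finite time blow-up for supercritical SQG in a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the unforced supercritical surface quasigeostrophic (SQG) equation can blow up in finite time in a bounded planar domain. The boundary is smooth except at one point, where it has a corner twisted into a logarithmic spiral. For all dissipation exponents in an interval ending at the critical one, smooth compactly supported data give unique local strong solutions, and small data give global ones. The solutions arising from an open set of large data blow up. For every supercritical exponent, such large data admit no global classical solution.
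\end{abstract}
\maketitle

\section{Introduction}
We consider the surface quasigeostrophic (SQG) equation
\begin{equation}\label{SQG}
\partial_t\theta+u\cdot\na\theta+\kappa\La^{2\alpha}\theta=0,\qquad u=R_D^\perp\theta:=\na^\perp\La^{-1}\theta,
\end{equation}
in a bounded domain $\Omega\subset\Rr^2\simeq\mathbb C$. Here $\La$ is the square root of the Dirichlet Laplacian, $\na^\perp=(-\partial_2,\partial_1)$ and $\kappa\ge0$. We work in the supercritical range $0<\alpha<\frac12$, where the scale invariant H\"older space is $C^{1-2\alpha}$.

The domain is defined as follows. Let $Q_\rho=\{|z|<\rho,\ \im z>0\}$. Fix a smooth bounded convex domain $U$ in the upper half-plane which contains $Q_4$ and is symmetric about the imaginary axis. For $0<\delta\le\frac1{10}$ put
\begin{equation}\label{domain}
\Omega=\Phi(U),\qquad \Phi(z)=z^\lambda,\qquad \lambda=2-\delta^2-i\delta,\qquad p=\frac1{2-\delta^2}>\frac12 .
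\end{equation}
This is a Jordan domain whose boundary has finite length and is smooth away from the origin, which we call the tip. The bi-Lipschitz map $x\mapsto x|x|^{i\delta p}$ sends $\Omega$ onto a domain with a single corner, of opening slightly less than $2\pi$.

A \emph{classical solution} on $[0,T]$ is a function $\theta\in C(\overline\Omega\times[0,T])\cap C^1(\Omega\times[0,T])$ which vanishes on $\partial\Omega$ and satisfies \eqref{SQG} pointwise, the operators being given by \eqref{formulas} below. It is a \emph{strong solution} if it is also bounded in $C^\sigma(\overline\Omega)$ for some $\sigma>1-2\alpha$. Our first result says that, for $\alpha$ close to $\frac12$, the tip does not affect local well-posedness or small data global existence.

\begin{theo}\label{wp}
Let $\frac{2-p}3<\alpha<\frac12$, $\kappa>0$ and $\theta_0\in C_c^\infty(\Omega)$.

1. Equation \eqref{SQG} has a unique strong solution with initial datum $\theta_0$ on a maximal interval $[0,T^*)$, $T^*>0$. If $T^*<\infty$, then
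\begin{equation}\label{blow}
\limsup_{t\to T^*}\|\theta(t)\|_{C^\sigma(\overline\Omega)}=\infty\qquad\text{for every }\sigma>1-2\alpha .
\end{equation}

2. If $A>0$ is small enough, the solution with initial datum $A\theta_0$ is global.
\end{theo}

Our main result is that global regularity fails for large data.

\begin{theo}\label{main}
If $\delta$ is sufficiently small, there exist $\Theta\in C_c^\infty(\Omega)$ and $\eps>0$ with the following property. For every $\alpha\in(0,\frac12)$ there is $A_0$ such that, whenever
\[
\kappa\ge0,\qquad A>A_0\kappa,\qquad \theta_0\in C_c^\infty(\Omega),\qquad\|\theta_0-\Theta\|_{C^3}\le\eps,
\]
equation \eqref{SQG} has no classical solution on $[0,1/A]$ with initial datum $A\theta_0$.
\end{theo}

Together, the two theorems give blow-up for exponents arbitrarily close to the critical one, in a fixed domain.

\begin{coro}
If $\frac{2-p}3<\alpha<\frac12$ and $\kappa>0$, then the strong solutions arising from the data of Theorem \ref{main} satisfy $0<T^*\le1/A$ and \eqref{blow}.
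\end{coro}

These results do not settle the supercritical problem in $\Rr^2$, in $\mathbb T^2$ or in domains with smooth boundary. The tip is essential. As at any re-entrant corner, the velocity is in general unbounded there, even for the global solutions of Theorem \ref{wp}. For $\alpha\le\frac{2-p}3$ we prove breakdown but not local existence. We show that $\theta$ becomes discontinuous at the tip if it remains classical long enough, and we do not exclude an earlier singularity.

The question of singularity formation for SQG goes back to Constantin, Majda and Tabak \cite{CMT}. Without boundaries, the critical equation $\alpha=\frac12$ is globally regular \cite{CV,KNV}, and so are logarithmically supercritical versions of it \cite{DKSV}. For $\alpha<\frac12$, solutions stay smooth while they are bounded in $C^\sigma$ with $\sigma>1-2\alpha$ \cite{CW,Sil}. Whether such a bound can fail is an open problem (see \cite{Kum} for a recent account), although solutions of linear equations with a prescribed supercritical drift can lose continuity \cite{SVZ}.

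In smooth bounded domains, the critical equation was first studied by Constantin and Ignatova \cite{CI,CI2}. Stokols and Vasseur \cite{SV} proved H\"older continuity up to the boundary, and Constantin, Ignatova and Q.-H. Nguyen \cite{CIN} proved global regularity. Our starting point is the paper of Constantin and H. Q. Nguyen \cite{CN}. In the supercritical case it gives local strong solutions, and global ones for small data, leaving large data open. The known boundary-driven singularities for related equations \cite{KRYZ,Z} concern inviscid models with a smoother velocity law. To our knowledge, no blow-up from smooth compactly supported data has been published for \eqref{SQG} with $\kappa>0$, in any domain.

The closest earlier work is on the 2D Euler equation. Kiselev and Zlato\v s \cite{KZ} obtained loss of continuity of the vorticity in a domain with cusps, and Lacave and Zlato\v s \cite{LZ} showed that trajectories can reach a re-entrant corner in finite time. From them we take the idea of driving fluid into a singular boundary point. Corners were used in a different way by Elgindi and Jeong \cite{EJ}. The idea of isolating one dominant mode of the velocity, to which all larger scales contribute, comes from Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{E}. In the range of Theorem \ref{wp}, however, the geometry alone cannot produce a singularity. By Proposition \ref{linear}, a diffusing passive scalar stays H\"older continuous in any velocity field $R_D^\perp f$, where $f$ vanishes on $\partial\Omega$ and is bounded in a subcritical H\"older space. The solution has to generate the singular flow itself.

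The mechanism is the following. At distance $r$ from the tip, the stream function is, up to terms whose velocity has size $\|\theta\|_{L^\infty}$, a combination of $\im z$ and $\im z^2$. The first mode turns around the tip. The second is an almost uniform stream along the axis of the corner. Since the spiral has no mirror symmetry, each dyadic annulus in which $\theta\approx1$ adds about $\delta$ to the speed of this stream. From one annulus to the next, only a fraction of order $2p-1\sim\delta^2$ of the speed is lost. The speed therefore saturates at a value $N\sim1/\delta$, much larger than $\|\theta\|_{L^\infty}=1$. When the coefficient of the first mode passes through zero, the stream fills the next annulus with fluid on which $\theta\approx1$, in a time of order $r/N$, and that fluid sustains the stream in turn. The dissipative loss at scale $r$ is $O(\kappa r^{1-2\alpha})$, which is summable over dyadic scales precisely when $\alpha<\frac12$. We have no quantitative control of derivatives near the wall, and use only $L^1$ estimates there. The incoming fluid is controlled by a local regularity lemma which needs only an $L^\infty$ bound outside a disc.

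Section \ref{pre} collects facts about $\Omega$ and $\La$. Theorems \ref{wp} and \ref{main} are proved in Sections \ref{sec:wp} and \ref{sec:main}. The local regularity lemma is proved in the Appendix.

\section{Preliminaries}\label{pre}
We write $\gamma=2\alpha$. Except in Section \ref{sec:wp}, the constants $C,c$ and those implied by $O(\cdot)$ and $\approx$ are independent of $\delta$, $\gamma$ and $\kappa$. Dependence on $\gamma$ is shown by a subscript. We use the following notation.
\begin{itemize}
\item $B_r=B(0,r)$, $\Omega_r=\Omega\cap B_r$, $d(x)=\dist(x,\partial\Omega)$ and $d_U(z)=\dist(z,\partial U)$.
\item $\La_0$ and $R_0^\perp$ are the operators of the whole plane. Functions on $\Omega$ are extended by zero, and $C_0^\sigma$ denotes the functions in $C^\sigma(\overline\Omega)$ which vanish on $\partial\Omega$.
\item $\chi:\Rr\to[0,1]$ is smooth, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$.
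\item $\zeta\in C_c^\infty(B_4)$ takes values in $[0,1]$ and equals $1$ on $B_{7/2}$.
\end{itemize}

Functions of $x=\Phi(z)$ are also regarded as functions of $z=|z|e^{i\vartheta}\in U$, with derivatives $\na_z$ and $\Delta_z$. We have
\begin{equation}\label{conf}
\begin{gathered}
|x|=|z|^{1/p}e^{\delta\vartheta},\qquad \arg x+\delta p\log|x|=\big(2-(1-p)\delta^2\big)\vartheta,\\
\Delta_z=m\Delta,\qquad m=|\Phi'|^2=|\lambda|^2|z|^{2/p-2}e^{2\delta\vartheta}.
\end{gathered}
\end{equation}
In particular $\Phi$ is injective on $\overline U$. Define the unit vector $e(r)=r^{-i\delta p}$. For $r\le1$, the set $\partial\Omega\cap B_{2r}$ lies within distance $C\delta r$ of the ray $[0,\infty)e(r)$.

Let $w$ solve $-\Delta_zw=1$ in $U$ with $w=0$ on $\partial U$, and put $\chi_n=\chi(nw)\in C_c^\infty(\Omega)$. The Hopf lemma and the Koebe distortion theorem give
\begin{equation}\label{koebe}
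w\approx d_U,\qquad d\approx w|\Phi'|\approx w|z|^{1/p-1},\qquad w\le Cd^p,\qquad|\na^kw|\le C_kwd^{-k}.
\end{equation}
Integrating over dyadic annuli in $z$, we deduce
\begin{equation}\label{layer}
|\Omega_r\cap\{d<s\}|\le Crs,\qquad\int_{\Omega_r\cap\{s\le w\le2s\}}d^{-1}dx\le Cr .
\end{equation}
Thus $d^{-b}$ is integrable for $b<1$, and $\|\na\chi_n\|_{L^1(\Omega_r)}\le Cr$.

We represent powers of $\La$ through the Dirichlet resolvent $J_s=(1-s^2\Delta)^{-1}$:
\begin{equation}\label{formulas}
\La^{-1}f=\frac2\pi\int_0^\infty J_sf\,ds,\qquad\La^\gamma f=c_\gamma\int_0^\infty(f-J_sf)\frac{ds}{s^{1+\gamma}} .
\end{equation}
These formulas agree with the spectral definition. The kernel of $J_s$ is symmetric, nonnegative, and bounded by the kernel of the whole plane resolvent $J_s^0$, which is a probability density decaying exponentially at scale $s$. For bounded $f$, the function $J_sf$ is continuous, vanishes on $\partial\Omega$, and satisfies $|J_sf|\le\min(1,Cs^{-2})\|f\|_\infty$. We recall the interior estimate
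\begin{equation}\label{decay}
|\na^kh(x)|\le C_k\ell^{-k}e^{-\ell/(4s)}\sup_{B(x,\ell)}|h|\qquad\text{if }h=s^2\Delta h\text{ in }B(x,\ell).
\end{equation}
For every $x_0$ and $r>0$ we also have
\begin{equation}\label{short}
\Big\|\na\int_0^rJ_sf\,ds\Big\|_{L^2(\Omega\cap B(x_0,2r))}\le Cr\|f\|_\infty .
\end{equation}
For the part of $f$ in $B(x_0,8r)$, this holds because the operator is bounded on $L^2$. For the remaining part, Caccioppoli's inequality bounds $\|\na J_sf\|_{L^2(\Omega\cap B(x_0,2r))}$ by $C\|f\|_\infty$ for each $s$.

\begin{lemm}\label{plane}
Let $B=B(x_0,4\ell)\subset\Omega$, let $f$ be bounded, and put $\tilde f=\zeta(\frac{x-x_0}\ell)f$ and $\mathcal M=\sup_B(|f|+\sup_s|J_sf|)$. Then in $B(x_0,3\ell)$ we have $R_D^\perp f=R_0^\perp\tilde f+V$ and, if $f\in C^1(\Omega)$, $\La^\gamma f=\La_0^\gamma\tilde f+F$. For all $k\ge0$ and all constant vectors $V_0$,
\[
\ell^k|\na^k(V-V_0)|\le C_k\big(\mathcal M+\ell^{-1}\|R_D^\perp f-V_0\|_{L^2(B)}\big),\qquad\ell^{k+\gamma}|\na^kF|\le C_{k,\gamma}\mathcal M .
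\]
\end{lemm}
\begin{proof}
The function $h_s=J_sf-J_s^0\tilde f$ satisfies $h_s=s^2\Delta h_s$ and $|h_s|\le2\mathcal M$ in $B(x_0,7\ell/2)$. There we have $F=-c_\gamma\int h_ss^{-1-\gamma}ds$, $\operatorname{div}V=0$ and $\operatorname{curl}V=\frac2\pi\int s^{-2}h_s\,ds$. By \eqref{decay} we obtain the bound on $F$, and $|\na^k\operatorname{curl}V|\le C_k\mathcal M\ell^{-k-1}$ in $B(x_0,13\ell/4)$. Since $\|R_0^\perp\tilde f\|_{L^2}\le C\mathcal M\ell$, interior elliptic estimates give the bound on $V$.
\end{proof}

In particular, the second integral in \eqref{formulas} converges locally uniformly for bounded $f\in C^1(\Omega)$. It is nonnegative at a point where $f$ attains a nonnegative global maximum. Hence, for any drift $u$ continuous in $\Omega\times[0,T]$, the comparison principle holds for classical solutions of
\begin{equation}\label{lin}
\partial_t\theta+u\cdot\na\theta+\kappa\La^\gamma\theta=0 .
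\end{equation}

\section{Proof of Theorem \ref{wp}}\label{sec:wp}
Put $\sigma_0=p-\frac12$. The assumption on $\alpha$ reads $(2-p)/\gamma<\frac32$, and it implies $1-\gamma<\sigma_0$. We fix $\mu<1$ so close to $1$ that
\begin{equation}\label{exponents}
\tau:=\frac{2-p}\gamma-\mu p<1-\sigma_0<\gamma,\qquad(1+\mu)p>1 .
\end{equation}
Note that $1-\tau\le\mu p$. It suffices to consider H\"older exponents $\sigma\in(1-\gamma,\sigma_0]$. In this section constants may depend on $\delta,\gamma,\kappa$ and $\sigma$.

\subsection{Technical lemmas}
We call a continuous divergence-free field $u$ in $\Omega$ \emph{$M$-admissible} if
\begin{equation}\label{adm}
\begin{gathered}
|u|\le Md^{p-1},\qquad|u\cdot\na w|\le Md^{\sigma-1}w,\\
|u(x)-u(x')|\le M\big(|x-x'|^\sigma+d(x)^{p-2}|x-x'|\big)\quad\text{for }|x-x'|\le d(x)/4 .
\end{gathered}
\end{equation}
The second condition says that the unbounded part of $u$ is tangent to the level sets of $w$.

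\begin{lemm}\label{vel}
(i) If $\|f\|_{C_0^\sigma}\le1$, then $R_D^\perp f$ is $C$-admissible and $|\La^{-1}f|\le Cd^p$.

(ii) If $\|f\|_\infty\le1$, then $\|R_D^\perp f\cdot\na\chi_n\|_{L^1}\le C$ for all $n$, with $C$ depending only on $\delta$.
\end{lemm}
\begin{proof}
We treat the two cases together, taking $\sigma=0$ in (ii). Let $v=J_sf$. We have $|J_s^0f-f|\le Cs^\sigma$, and $v-J_s^0f$ solves the homogeneous equation with boundary values $O(s^\sigma)$. Hence
\[
|v-f|\le Cs^\sigma,\qquad|\Delta v|\le Cs^{\sigma-2}.
\]
Fix $x=\Phi(z)$ and write $d=d(x)$. For $d\le s\le\operatorname{diam}\Omega$, put $\rho=d_U(z)(s/d)^p\le C$. On $U\cap B(z,2\rho)$ we have $|z'|\le3|z|\rho/d_U(z)$, so \eqref{koebe} gives $\rho|\Phi'(z')|\le Cd\,(\rho/d_U(z))^{1/p}=Cs$. On this set we therefore have $|v|+\rho^2|\Delta_zv|\le Cs^\sigma$.

Choose $\beta\in(\frac1{2p},1)$, so that $p(1+\beta)>1+\sigma$. The boundary $C^{1,\beta}$ estimate in $U$ gives $\rho|\na_zv|+\rho^{1+\beta}[\na_zv]_\beta\le Cs^\sigma$ on $U\cap B(z,\rho)$. Since $\na_z^\perp v\cdot\na_zw$ vanishes on $\partial U$, we obtain at the point $x$
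\begin{equation}\label{large}
|\na v|\le Cs^\sigma(d/s)^pd^{-1},\qquad|\na^\perp v\cdot\na w|\le Cs^\sigma(d/s)^{p(1+\beta)}wd^{-2}.
\end{equation}
For larger $s$ we have $|v|+|\Delta v|\le Cs^{-2}$, so the bounds for $s=\operatorname{diam}\Omega$ hold with an extra factor $s^{-2}$. Thus the range $s\ge d$ in \eqref{formulas} contributes at most $Cd^{p-1}$ to $|R_D^\perp f|$, and at most $Cd^{\sigma-1}w$ to $|R_D^\perp f\cdot\na w|$.

In case (i), for $s\le d$, the interior estimate for $v-f(x)$ in $B(x,s/2)$ gives $|\na v(x)|\le Cs^{\sigma-1}$. This range contributes $Cd^\sigma$ to the velocity, and the first two bounds in \eqref{adm} follow. The third follows from Lemma \ref{plane} with $\ell=d/8$, because $[R_0^\perp\tilde f]_\sigma\le C[\tilde f]_\sigma\le C$. Integrating the first bound from the nearest boundary point gives $|\La^{-1}f|\le Cd^p$.

In case (ii), cover the support of $\na\chi_n$ by discs $B=B(x_0,d(x_0)/4)$ of bounded overlap, on which $nw\approx1$. Use \eqref{short} for $s\le2d(x_0)$, and \eqref{large} for larger $s$. This gives $\int_B|R_D^\perp f\cdot\na\chi_n|\le C\int_Bd^{-1}$, and we conclude by \eqref{layer}.
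\end{proof}

We use the following interior estimate of Silvestre \cite[Theorem 1.1]{Sil}. Let $1-\gamma<\sigma<1$ and $b,F\in L^\infty([-1,0];C^\sigma(B_1))$. If $v$ is bounded on $\Rr^2\times[-1,0]$ and solves $\partial_tv+b\cdot\na v+\La_0^\gamma v=F$ in $B_1\times[-1,0]$, then
\begin{equation}\label{sil}
\|v\|_{L^\infty([-1/2,0];C^{1,\sigma+\gamma-1}(B_{1/2}))}\le C\big(\|v\|_\infty+\|F\|_{L^\infty C^\sigma}\big),
\end{equation}
where $C$ depends only on $\gamma$, $\sigma$ and the norm of $b$.

\begin{prop}\label{linear}
Let $u$ be continuous in $\Omega\times[0,T]$ and $M$-admissible at each time. Let $\theta$ be a classical solution of \eqref{lin} with datum $\theta_0\in C_c^\infty(\Omega)$. Then
\begin{equation}\label{apriori}
|\theta|\le Kw^\mu,\qquad|\na\theta|\le Kd^{-\tau},\qquad\|\theta\|_{C^{1-\tau}}\le K,\qquad\int_0^\infty|\theta-J_s\theta|\frac{ds}{s^{1+\gamma}}\le Kd^{1-\tau-\gamma}.
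\end{equation}
Moreover, $\na\theta(t)$ is bounded in $C_{loc}^{\sigma+\gamma-1}(\Omega)$, and $\theta\in C([0,T];C_0^\sigma)$. All these bounds, and the modulus of continuity in time, depend only on $M$, $\theta_0$ and an upper bound for $T$. There is $M_*>0$ such that $K$ is independent of $T$ when $M\le M_*$.
\end{prop}
\begin{proof}
{\bf Step 1.} A barrier. Let $W=w^\mu$. By the Hopf lemma,
\[
-\Delta_zW=\mu w^{\mu-1}+\mu(1-\mu)w^{\mu-2}|\na_zw|^2\ge cw^{\mu-2},
\]
that is, $-\Delta W\ge cWd^{-2}$. The function $y=W-J_sW$ vanishes on $\partial\Omega$ and satisfies $(1-s^2\Delta)y\ge cs^2Wd^{-2}$, so $y\ge0$. For $d(x)\le s\le2d(x)$, comparison in $B(x,d(x)/2)$ gives $y(x)\ge cW(x)$. Hence $\La^\gamma W\ge cd^{-\gamma}W$, and
\[
u\cdot\na W+\kappa\La^\gamma W\ge(c\kappa d^{-\gamma}-Md^{\sigma-1})W\ge-LW
\]
for some $L=L(M)\ge0$, because $\sigma-1>-\gamma$. We can take $L=0$ if $M\le M_*$, with $M_*$ small. The comparison principle gives $|\theta|\le C(\theta_0)e^{Lt}W\le KW$. It follows that $|J_s\theta|\le KW$ for all $s$.

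{\bf Step 2.} The gradient. Fix $(x_0,t_0)$, write $d=d(x_0)$, and apply Lemma \ref{plane} in $B(x_0,d/2)$, where $\mathcal M\le CKd^{\mu p}$. In $B(x_0,3d/8)$ we obtain
\[
\partial_t\tilde\theta+u\cdot\na\tilde\theta+\kappa\La_0^\gamma\tilde\theta=-\kappa F .
\]
Extend $\tilde\theta$ and $u$ to $t<0$ by their initial values. For $t<0$ the right-hand side becomes $u\cdot\na\tilde\theta_0+\kappa\La_0^\gamma\tilde\theta_0$. This vanishes unless $d\ge c(\theta_0)$, and in that case it is bounded in $C^\sigma$ by $C(M,\theta_0)$.

Let $\ell=c(M)d^{(2-p)/\gamma}$, and let $X(t)$ be a trajectory of $u$ with $X(t_0)=x_0$. If $c(M)$ is small, the first bound in \eqref{adm} shows that $B(X(t),\ell)\subset B(x_0,d/4)$ for $0\le t_0-t\le\ell^\gamma/\kappa$. In the variables $y=(x-X(t))/\ell$ and $\kappa(t-t_0)/\ell^\gamma$, the drift is $\kappa^{-1}\ell^{\gamma-1}(u(X+\ell y)-u(X))$. Its norm in $C^\sigma(B_1)$ is at most
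\[
CM\big(\ell^{\sigma+\gamma-1}+\ell^\gamma d^{p-2}\big)\le C(M).
\]
The rescaled solution and right-hand side are $O(d^{\mu p})$. After enlarging $K$, \eqref{sil} gives $|\na\theta(x_0,t_0)|\le Kd^{-\tau}$, as well as the local H\"older bound on $\na\theta$.

{\bf Step 3.} The remaining bounds. We now know that $|\theta|\le CKd^{1-\tau}$ and $|\na\theta|\le Kd^{-\tau}$. Hence $|\theta(x)-\theta(x')|\le CK\min(|x-x'|^{1-\tau},d(x)^{-\tau}|x-x'|)$ for all $x'$. For $s\le d$, using \eqref{decay}, we get
\[
|\theta-J_s\theta|\le|\theta-J_s^0\theta|+|J_s^0\theta-J_s\theta|\le CK\big(sd^{-\tau}+s^{1-\tau}e^{-d/(4s)}\big)\le CKsd^{-\tau}.
\]
For $s\ge d$ we have $|\theta-J_s\theta|\le2KW\le CKd^{1-\tau}$. This proves \eqref{apriori}. The equation then gives $|\partial_t\theta|\le Cd^{-2}$, so that $|\theta(t)-\theta(t')|\le C\min(d^{\mu p},|t-t'|d^{-2})$. This is a modulus of continuity in time with values in $L^\infty$. Interpolation gives one in $C^\sigma$, since $\sigma<1-\tau$.
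\end{proof}

\begin{lemm}\label{hardy}
If $\beta>\tau/2$, then $\|d^{-\tau/2}v\|_{L^2}+\|d^{-\tau/2}R_D^\perp v\|_{L^2}\le C\|\La^\beta v\|_{L^2}$.
\end{lemm}
\begin{proof}
After a dyadic decomposition of the spectrum, it suffices to prove that for $f\in H_0^1$ with $\Delta f\in L^2$, and small $s$,
\[
\|(s/d)^{\tau/2}f\|_{L^2}\le C\big(\|f\|_{L^2}+s\|\na f\|_{L^2}\big),\qquad\|(s/d)^{\tau/2}\na f\|_{L^2}\le C\big(\|\na f\|_{L^2}+s\|\Delta f\|_{L^2}\big).
\]
The first bound follows from Hardy's inequality $\|f/d\|_{L^2}\le C\|\na f\|_{L^2}$, which transfers from $U$ by \eqref{koebe}.

For the second, cover $\{d<s\}$ by the images of sets $U_i=U\cap B(z_i,\rho_i)$, where $z_i\in\partial U$, $\rho_i(|z_i|+\rho_i)^{1/p-1}=Cs$, and the doubled sets $U_i'$ have bounded overlap. The boundary $H^2$ estimate in $U$ and the Poincar\'e and Sobolev inequalities give, for every finite $q$,
\[
\rho_i^{1-2/q}\|\na_zf\|_{L^q(U_i)}\le C_q\big(\|\na f\|_{L^2(\Phi(U_i'))}+s\|\Delta f\|_{L^2(\Phi(U_i'))}\big).
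\]
On $U_i$ we have $s/d\le C(\rho_i/d_U)\big((|z_i|+\rho_i)/|z|\big)^{1/p-1}$. Since $1/p<2$, the average of $(s/d)^b$ over $U_i$ is bounded for each $b<1$. We apply H\"older's inequality with $\tau<b<1$ and sum over $i$.
\end{proof}

\subsection{Uniqueness}
Let $\theta_1,\theta_2$ be strong solutions with the same datum. By Lemma \ref{vel}, both satisfy \eqref{apriori}. Their difference $v$ solves
\[
\partial_tv+u_1\cdot\na v+\kappa\La^\gamma v=-R_D^\perp v\cdot\na\theta_2 .
\]
We multiply by $v$ and integrate. All terms are absolutely integrable, by \eqref{apriori} and \eqref{exponents}. The transport term equals $-\frac12\lim_n\int v^2u_1\cdot\na\chi_n$, which is zero by Lemma \ref{vel} (ii). By Fubini's theorem, $\int v\La^\gamma v=\|\La^{\gamma/2}v\|_{L^2}^2$. Lemma \ref{hardy} with $\tau/2<\beta<\gamma/2$ and interpolation yield
\[
\frac12\frac d{dt}\|v\|_{L^2}^2+\kappa\|\La^{\gamma/2}v\|_{L^2}^2\le CK\|\La^\beta v\|_{L^2}^2\le\kappa\|\La^{\gamma/2}v\|_{L^2}^2+C(K)\|v\|_{L^2}^2 .
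\]
Hence $v=0$.

\subsection{Local existence}
Let $\theta$ be a strong solution on $[0,T_1]$ with $\|\theta\|_{C^\sigma}\le M_0$. We allow $T_1=0$, in which case $\theta$ is just the datum. We show that $\theta$ extends to $[0,T_1+h]$, where $h>0$ depends only on $M_0$, $\theta_0$ and an upper bound for $T_1$. This proves both local existence and \eqref{blow}.

Let $\theta_n$ solve \eqref{lin} with datum $\theta_0$ and drift $u_n$. Here $u_n$ is a spatial mollification of $\na^\perp(\chi_n\La^{-1}f_n)$, where $f_n=\theta$ on $[0,T_1]$ and
\[
f_n(t)=\theta(T_1)+\theta_n\big(\max(t-\tfrac1n,T_1)\big)-\theta_n(T_1)\qquad\text{for }t\ge T_1 .
\]
This is a linear problem on $[0,T_1]$ and on each subsequent interval of length $1/n$. The drift is smooth and compactly supported in $\Omega$, so interior elliptic estimates give $\|[\Delta^k,u_n\cdot\na]f\|_{L^2}\le C\|\La^{2k}f\|_{L^2}$. The Galerkin method (compare \cite[Appendix 2]{CN}) then yields a solution in the domain of every power of $\La$, and this solution is classical.

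Suppose that $\|f_n\|_{C^\sigma}\le M_0+1$ up to some time. Then $u_n$ is $C(M_0+1)$-admissible up to that time, provided the mollification radius is small enough in terms of $n$. This follows from Lemma \ref{vel} (i), because $\na^\perp\chi_n\cdot\na w=0$ and $|\na^k\chi_n|\le C_kd^{-k}$. The modulus of continuity in Proposition \ref{linear} is therefore independent of $n$. Choose $h\le1$ so that its value at $h$ is at most $1$. Induction over the intervals shows that $\|f_n\|_{C^\sigma}\le M_0+1$ on $[0,T_1+h]$.

By Proposition \ref{linear}, a subsequence of $\theta_n$ converges in $C([0,T_1+h];C_0^\sigma)$. Along it, $\na\theta_n$, $\La^\gamma\theta_n$ and $u_n$ converge locally uniformly, and hence so does $\partial_t\theta_n$. On $[0,T_1]$ the limit solves \eqref{lin} with drift $R_D^\perp\theta$, so it equals $\theta$ by the comparison principle. Consequently $f_n$ and $\theta_n$ have the same limit, which is the desired extension.

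\subsection{Global existence}
Choose $M_0>0$ so that $R_D^\perp f$ is $M_*$-admissible whenever $\|f\|_{C_0^\sigma}\le M_0$. As long as the solution with datum $A\theta_0$ satisfies $\|\theta\|_{C^\sigma}\le M_0$, Proposition \ref{linear} applied to $\theta/A$ gives $\|\theta\|_{C^\sigma}\le CKA$, with $K$ independent of time and of $A$. If $CKA<M_0$, this bound persists by continuity, and $T^*=\infty$ by \eqref{blow}. \qed

\section{Proof of Theorem \ref{main}}\label{sec:main}
Now $\gamma\in(0,1)$ is arbitrary. From Section \ref{sec:wp} we use only Lemma \ref{vel} (ii), which does not involve $\gamma$.

\subsection{The velocity near the tip}
Let $h_j=\im z^j$. Suppose that $v$ vanishes on the flat part of $\partial Q_{2\rho}$, and that $|v|\le1$ and $|\Delta_zv|\le\rho^{-2}(|z|/\rho)^{3/2}$ in $Q_{2\rho}$. Then there are unique numbers $P_1(v),P_2(v)$ such that
\begin{equation}\label{taylor}
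|P_j(v)|\le C\rho^{-j},\qquad\big|\na_z\big(v-P_1(v)h_1-P_2(v)h_2\big)\big|\le C|z|^2\rho^{-3}\quad\text{in }Q_\rho .
\end{equation}
To see this, extend $v$ oddly and write it as a harmonic function plus a Newtonian potential. In the gradient of the potential, use $\frac1{z-z'}+\frac1{z'}+\frac z{z'^2}=\frac{z^2}{z'^2(z-z')}$. By \eqref{conf}, estimate \eqref{taylor} applies to $v=J_sf$ with $|f|\le1$. We take $\rho=2s^p$ if $s\le1$. If $s\ge1$ we take $\rho=2$ and gain a factor $s^{-2}$.

\begin{lemm}\label{tip}
There are locally Lipschitz functions $K_1\ge0$ and $K_2$ on $\Rr^2\setminus\{0\}$, vanishing outside $\Omega$, such that
\begin{equation}\label{kernels}
|K_j|+|x||\na K_j|\le C|x|^{-1-jp},\qquad K_1\ge c|x|^{-1-p}\quad\text{if }|x|\le1,\ \tfrac\pi8\le\vartheta\le\tfrac{7\pi}8 ,
\end{equation}
and such that the following holds. Put
\[
a(f)=\int_\Omega K_1f\,dx,\qquad b_r(f)=r^{2p-1}\int_{|x|>r}K_2f\,dx .
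\]
Then, for $|f|\le1$ and $0<r\le1$,
\begin{gather}
b_r(f)=\frac2\pi r^{2p-1}\int_r^\infty P_2(J_sf)\,ds+O(1),\label{br}\\
\|R_D^\perp f+b_r(f)e(r)\|_{L^2(\Omega_{2r})}\le Cr\big(1+|a(f)|r^{p-1}+\delta|b_r(f)|\big).\label{stream}
\end{gather}
\end{lemm}
\begin{proof}
Let $G$ be the Green function of $U$, and put $\Gamma_j(z')=P_j(G(\cdot,z'))$. The function $\Gamma_j$ is harmonic and vanishes on $\partial U\setminus\{0\}$. Since $G$ lies between the Green functions of $Q_4$ and of the half-plane, we have $|\Gamma_j|\le C|x|^{-jp}$, and $\Gamma_1\ge c|x|^{-p}$ in the sector appearing in \eqref{kernels}. Taking Fourier coefficients of the Green representation on small semicircles gives $P_j(v)=-\int_\Omega\Gamma_j\Delta v\,dx$, for $v\in H_0^1$ with $\Delta v$ bounded. Therefore
\[
P_j(J_sf)=s^{-2}\int_\Omega k_{j,s}f\,dx,\qquad k_{j,s}=\Gamma_j-J_s\Gamma_j .
\]
Here $|J_s\Gamma_j|\le CJ_s^0(|x|^{-jp})\le Cs^{-jp}$. The function $k_{j,s}$ solves $k=s^2\Delta k$ and vanishes on $\partial\Omega\setminus\{0\}$. For $|x|\ge s$ we compare it with the supersolution $Cs^{-jp}e^{-|x|/s}$. We then apply the boundary gradient estimate in $U\cap B(z,|z|/2)$, and find
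\begin{equation}\label{ks}
|k_{j,s}|+|x||\na k_{j,s}|\le C|x|^{-jp}e^{-c|x|/s}.
\end{equation}
Define $K_j=\frac2\pi\int_0^\infty s^{-2}k_{j,s}\,ds$. The upper bounds in \eqref{kernels} follow. Since $J_s$ preserves positivity, $k_{1,s}\ge0$. In the sector we have $k_{1,s}\ge\Gamma_1/2$ for $s\ge C|x|$, which gives the lower bound.

By \eqref{ks}, the integral of $s^{-2}|k_{2,s}|$ over $\{|x|<r<s\}\cup\{s<r<|x|\}$ is at most $Cr^{1-2p}$. This proves \eqref{br}. Since $|P_1(J_sf)|\le Cs^{-p}$, we also have $\frac2\pi\int_r^\infty P_1(J_sf)\,ds=a(f)+O(r^{1-p})$.

To prove \eqref{stream}, split the first integral in \eqref{formulas} at $s=r$. The part $s<r$ is estimated by \eqref{short}. For $s>r$, the gradient of the remainder in \eqref{taylor} has norm at most $C(r/s)^{3p}$ in $L^2(\Omega_{2r})$, and this integrates to $Cr$. Next, $\|\na h_1\|_{L^2(\Omega_{2r})}\le Cr^p$. Finally, $\na^\perp h_2$ is the complex conjugate of $-\frac2\lambda z^{2-\lambda}$. Writing $z=r^pz'$, we obtain in $\Omega_{2r}$
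\[
r^{1-2p}\na^\perp h_2=-e(r)+O\big(\delta(1+|\log(|x|/r)|)\big).
\]
Together with \eqref{br}, these estimates give \eqref{stream}.
\end{proof}

The twist of the domain is used only in the next lemma.

\begin{lemm}\label{twist}
There are $N\approx1/\delta$ and $r_\delta\in(0,1]$ such that $|b_r(1)|\le CN$ for all $r>0$, and $|b_r(1)+N|\le C$ for $r\le r_\delta$.
\end{lemm}
\begin{proof}
For $s\le1$ put $v(z)=(J_s1)(\Phi(s^pz))$. Then $0\le v\le1$ and $-\Delta_zv=m(1-v)$ in $s^{-p}U$. Let a star denote composition with $z\mapsto-\bar z$, and let $y=v^*-v$. Then
\[
-\Delta_zy+m^*y=(m^*-m)(1-v),\qquad m^*/m=e^{2\delta(\pi-2\vartheta)}.
\]
In the right half of $s^{-p}U$ we have $0\le m^*-m\le C\delta m^*$, and $y$ vanishes on the boundary of this half. Hence $0\le y\le C\delta$ there. By \eqref{taylor}, $|P_2(y)|\le C\delta$. Also $P_1(y)=0$ and $P_2(y)=-2P_2(v)$.

Since $v\le C|z|$, the right-hand side of the equation is at least $c\delta$ on a fixed disc $B$ in the quarter disc $\{|z|<1,\ 0<\vartheta<\pi/2\}$. Thus $y\ge c\delta y_0$, where $(-\Delta_z+C)y_0=\mathbf 1_B$ in the quarter disc, with zero boundary values. The function $y_0$ is positive and independent of $s$ and $\delta$. Near the origin, its $\sin2\vartheta$ Fourier coefficient is a positive multiple of the Bessel function $I_2(\sqrt C|z|)$, so it is at least $c|z|^2$. We conclude that
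\[
c\delta\le-P_2(v)=-s^{2p}P_2(J_s1)\le C\delta .
\]
As $s$ decreases to $0$, the domains $s^{-p}U$ increase, so $v$ increases. It converges uniformly on $Q_4$, by elliptic estimates. Applying \eqref{taylor} to differences, we see that $-P_2(v)$ has a limit $k\approx\delta$. Since $2p-1\approx\delta^2$, the lemma follows from \eqref{br}, with $N=\frac{2k}{\pi(2p-1)}$. For $r>1$ we simply use \eqref{kernels}.
\end{proof}

\subsection{Integral estimates}
In this subsection $\theta$ is a classical solution with $|\theta|\le1$, and $\kappa\le\kappa_0$, where $\kappa_0=\kappa_0(\gamma,\delta)$ is small. We write
\[
g=1-\theta\in[0,2],\qquad a(t)=a(\theta(t)).
\]

\begin{lemm}\label{balance}
Let $r\le2\operatorname{diam}\Omega$. Let $\phi(x,t)$ be Lipschitz and supported in $|x|\le2r$, with $|\phi|+r|\na\phi|\le H$. It need not vanish on $\partial\Omega$. Then, in the sense of distributions in $t$,
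\[
\Big|\frac d{dt}\int_\Omega g\phi-\int_\Omega g(\partial_t\phi+u\cdot\na\phi)\Big|\le C_\gamma\kappa Hr^{2-\gamma}\le\delta Hr .
\]
\end{lemm}
\begin{proof}
Since $\La^{-1}\theta\in H_0^1$, we have $\int_\Omega u\cdot\na\phi=0$, so we may replace $g$ by $\theta$. We test \eqref{SQG} with $\phi_n=\chi_n\phi$. The term $\int\theta\phi\,u\cdot\na\chi_n$ tends to zero by Lemma \ref{vel} (ii), because $\theta$ tends to zero uniformly at $\partial\Omega$. By \eqref{layer} and \eqref{decay},
\[
\|\phi_n-J_s\phi_n\|_{L^1}\le Cs\|\na\phi_n\|_{L^1}+\int_\Omega|\phi_n|(1-J_s1)\le CHrs .
\]
The left-hand side is also at most $CHr^2$. Hence $|\int\phi_n\La^\gamma\theta|\le C_\gamma Hr^{2-\gamma}$.
\end{proof}

\begin{lemm}\label{slow}
Let $\delta$ be small, let $r\le1$, and let $I$ be a compact time interval with $N|I|\le r$. Suppose that $|b_\rho(g(t))|\le N$ for all $\rho\ge r$ and $t\in I$, and that $|a|\le r^{1-p}$ at some point of $I$. Then, for $\rho\ge r$ and $j=1,2$,
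\[
\sup_I|a|\le Cr^{1-p},\qquad\osc_I\int_\Omega\chi(|x|/\rho)K_jg\,dx\le Cr\rho^{-jp}.
\]
\end{lemm}
\begin{proof}
Let $\mathcal A=r^{p-1}\sup_I|a|$. By \eqref{stream} and Lemma \ref{twist}, $\|u\|_{L^1(\Omega_{2\rho})}\le C\rho^2(N+\mathcal A)$ for $r\le\rho\le1$. This also holds for $\rho>1$, because $\|u\|_{L^2}\le C$. We apply Lemma \ref{balance} to the functions $\big(\chi(|x|/\rho')-\chi(|x|/2\rho')\big)K_j$, for $\rho'=\rho,2\rho,4\rho,\dots$, and sum using \eqref{kernels}. This bounds the oscillation by $Cr\rho^{-jp}(1+\mathcal A/N)$. Now take $j=1$ and $\rho=r$. Since $\int_{\Omega_r}K_1\le Cr^{1-p}$, we get $\mathcal A\le C+C\mathcal A/N$. Hence $\mathcal A\le C$ for small $\delta$.
\end{proof}

\subsection{Breakdown}
For $A'>0$, the function $\theta(x,t/A')/A'$ solves \eqref{SQG} with $\kappa/A'$ in place of $\kappa$. The profile $\Theta$ will satisfy $\|\Theta\|_\infty=1$, and we take $A'=A\|\theta_0\|_\infty$. It therefore suffices to derive a contradiction from the following assumptions: $\kappa\le\kappa_0$, and $\theta$ is a classical solution on $[0,\frac12]$ whose datum satisfies $|\theta_0|\le1$ and is close to $\Theta$ in $C^3$. By the maximum principle, $|\theta|\le1$.

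The parameters are chosen in this order. First come large absolute constants $L\ge2$ and $R\ge10L$. Then $\delta$ is taken small, a length $\ell_0$ small, an integer $n_0$ large, and $\eps$ small. The last parameter is $\kappa_0$, and it is the only one that depends on $\gamma$.

{\bf Step 1.} The datum. Let $e=e(R\ell_0)$. By \eqref{kernels} and \eqref{conf}, there are an absolute constant $c_0\in(0,\frac12]$ and a function $g_1\in C_c^\infty(B(i\ell_0e,\ell_0/4))$ such that $0\le g_1\le1$ and $a(g_1)=2c_0\ell_0^{1-p}$. There is also an absolute constant $r_*>0$ such that $g_2=\chi(|x|/r_*)$ satisfies $a(g_2)\ge\frac34a(1)\ge c$. We require $4R\ell_0\le\min(r_*,r_\delta)$. For small $\ell_0$ there is $\beta\in(0,\frac43]$ such that $a(1-g_1-\beta g_2)=-c_0\ell_0^{1-p}$. Put
\[
\Theta=\chi_{n_0}(1-g_1-\beta g_2).
\]
By the choice of $n_0$ and $\eps$, the bounded function $g(0)-g_1-\beta g_2$ is as small as we wish in $L^1$. In view of \eqref{kernels}, we may thus assume
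\begin{equation}\label{initial}
\|g(0)-g_1\|_{L^1(\Omega_{2R\ell_0})}\le\delta\ell_0^2,\qquad|a(0)+c_0\ell_0^{1-p}|\le\tfrac18c_0\ell_0^{1-p},\qquad\sup_{\rho\ge\ell_0}|b_\rho(g(0))|\le C .
\end{equation}

{\bf Step 2.} The coefficient $a$ changes sign. Let $T=L\ell_0/N\le\frac12$. Apply Lemma \ref{slow} with $r=L\ell_0$ and $I=[0,t]$, $t\le T$. By \eqref{initial}, it improves the bound $|b_\rho(g)|\le N$ to $|b_\rho(g)|\le C$. (Replacing the smooth cutoff by the sharp one changes $b_\rho$ by $O(1)$.) Since $C<N$, a continuity argument shows that the lemma applies on $[0,T]$, and
\begin{equation}\label{top}
|b_\rho(g(t))|\le C\qquad\text{for }\rho\ge L\ell_0,\ t\le T .
\end{equation}
Now \eqref{stream} and Lemma \ref{twist} give $\|u-Ne\|_{L^2(\Omega_{2R\ell_0})}\le CR\ell_0$.

Let $\phi=\big(\chi(R|x|/\ell_0)-\chi(|x|/R\ell_0)\big)K_1$. Lemma \ref{balance}, with the test function $\phi(x+N(t-t')e)$ for $0\le t'\le t$, gives
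\[
\Big|\int_\Omega g(t)\phi-\int_\Omega g(0)\phi(\cdot+Nte)\Big|\le C_R\delta\ell_0^{1-p}.
\]
In $a(t)-a(0)=\int K_1(g(0)-g(t))$, the inner part of $K_1-\phi$ contributes at most $C(\ell_0/R)^{1-p}$. By Lemma \ref{slow}, the outer part contributes at most $CL\ell_0(R\ell_0)^{-p}$. Therefore
\[
a(t)-a(0)=\int g_1(x)\big(K_1(x)-K_1(x+Nte)\big)dx+O\big((R^{p-1}+LR^{-p}+C_R\delta)\ell_0^{1-p}\big).
\]
By \eqref{kernels}, the integral is at most $\frac14c_0\ell_0^{1-p}$ when $Nt\le c_1\ell_0$, with $c_1$ a small absolute constant. At $t=T$ it is at least $(2c_0-CL^{-1-p})\ell_0^{1-p}\ge\frac74c_0\ell_0^{1-p}$, for $L$ large. We choose $R$, and then $\delta$, so that the error term is at most $\frac18c_0\ell_0^{1-p}$. Then $a(t)<0$ for $Nt\le c_1\ell_0$, while $a(T)>0$. Hence there is $t_*$ such that
\[
a(t_*)=0,\qquad r_0:=Nt_*\in[c_1\ell_0,L\ell_0].
\]

{\bf Step 3.} The induction hypotheses. Define
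\[
r_n=64^{-n}r_0,\quad t_n=t_*-\frac{r_n}N,\quad e_n=e(r_n),\quad X_n(t)=-N(t_*-t)e_n,\quad G_n=B\Big(-r_ne_n,\frac{r_n}{10}\Big).
\]
Note that $|e_{n+1}-e_n|\le C\delta$. For $t\in[t_n,t_{n+1}]$, the disc $B(X_n(t),r_{n+1}/2)$ lies in $\Omega_{2r_n}$. We may therefore set
\[
\theta^n(y,t')=\zeta(y)\,\theta\Big(X_n(t)+\frac{r_{n+1}}8y,\,t\Big),\qquad t=t_n+t'(t_{n+1}-t_n),\quad0\le t'\le1 .
\]
Let $\eta_n=\delta^2+C_\gamma\kappa\sum_{k<n}r_k^{1-\gamma}$, where $C_\gamma$ is the constant found in Step 6. Since $\gamma<1$, we have $\eta_n\le2\delta^2$ for all $n$, if $\kappa_0$ is small. With $S_j$ and $j_0$ as in Lemma \ref{local}, we prove by induction on $n$ that
\begin{align}
&g(t_n)\le\eta_n\quad\text{in }G_n,\label{H1}\\
&\|(1-S_j)\theta^n(0)\|_{L^2(B_3)}\le2^{-3j}\quad\text{for }j\ge j_0,\label{H2}\\
&\int_{\Omega_{r_k}}g(t)\,dx\le\delta^{3/2}r_k^2\quad\text{for }1\le k\le n,\ t\in[t_k,t_*].\label{H3}
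\end{align}
The disc $G_0$ misses the supports of $g_1$ and $g_2$, because $|e_0-e|\le C\delta$. Its distance to $\partial\Omega$ is at least $c_1\ell_0/2$. So $\Theta=1$ on $G_0$ for large $n_0$, and the case $n=0$ holds for small $\eps$. Assume now \eqref{H1}--\eqref{H3} for some $n$.

{\bf Step 4.} The stream persists at scale $r_n$. Let $t\in[t_n,t_*]$ and $\rho\ge r_n$. The region $|x|>r_1$ contributes $O(1)$ to $b_\rho(g(t))$, by \eqref{top} and \eqref{kernels}. By \eqref{H3}, an annulus $r_{k+1}<|x|<r_k$ with $k\ge1$ and $r_k>\rho$ contributes at most $C\delta^{3/2}(\rho/r_k)^{2p-1}$. Summing the geometric series, we get
\[
|b_\rho(g(t))|\le C+\frac{C\delta^{3/2}}{2p-1}\le C\delta^{-1/2}\le N .
\]
Since $a(t_*)=0$, Lemma \ref{slow} gives $|a(t)|\le Cr_n^{1-p}$. By \eqref{stream} and Lemma \ref{twist}, on $[t_n,t_*]$ we can write
\begin{equation}\label{uniform}
u=\tilde N(t)e_n+u',\qquad|\tilde N(t)-N|\le C\delta^{-1/2},\qquad\|u'\|_{L^2(\Omega_{2r_n})}\le Cr_n .
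\end{equation}

{\bf Step 5.} The stream fills the next scale. Let $\phi_0$ be smooth and nonincreasing, equal to $1$ on $[0,\frac1{16}]$ and to $0$ on $[\frac1{10},\infty)$. For $t\in[t_n,t_*]$ put
\[
\phi(x,t)=\phi_0\Big(\frac{|x-X_n(t)|}{r_n}+\frac{N(t-t_n)}{32r_n}\Big).
\]
Then $\phi(t_n)$ vanishes outside $G_n$, and $\phi(t)=1$ on $B_{r_{n+1}}$ for $t\ge t_{n+1}$. Moreover $\partial_t\phi+Ne_n\cdot\na\phi=-\frac N{32}|\na\phi|$. Since $|\tilde N-N|\le N/64$,
\[
\partial_t\phi+u\cdot\na\phi\le\Big(|u'|-\frac N{64}\Big)|\na\phi|\le\frac{16}N|u'|^2|\na\phi| .
\]
As $0\le g\le2$, Lemma \ref{balance} and \eqref{uniform} give $\frac d{dt}\int_\Omega g\phi\le C\delta r_n$. We integrate over a time at most $r_n/N$ and use \eqref{H1}:
\[
\int_{\Omega_{r_{n+1}}}g(t)\,dx\le C\delta^2r_{n+1}^2\qquad\text{for }t\in[t_{n+1},t_*].
\]
For small $\delta$ this proves \eqref{H3} for $n+1$.

{\bf Step 6.} The incoming fluid stays regular. Let $\ell=r_{n+1}/8$ and $\eps_1=(t_{n+1}-t_n)/\ell=504/N$. Apply Lemma \ref{plane} in $B(X_n(t),4\ell)$ with $V_0=Ne_n$, and use \eqref{uniform}. In $B_3\times[0,1]$ we obtain
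\[
\partial_{t'}\theta^n+(\eps_1R_0^\perp\theta^n+V)\cdot\na\theta^n+\nu\La_0^\gamma\theta^n=F,
\]
where $V$ is divergence-free and
\[
\nu=\kappa\eps_1\ell^{1-\gamma},\qquad\|V\|_{C^8(B_3)}\le C\eps_1\delta^{-1/2}\le C\delta^{1/2},\qquad\|F\|_{C^8(B_3)}\le C_\gamma\nu .
\]
By \eqref{H2}, Lemma \ref{local} applies if $\delta$ and $\kappa_0$ are small. Its second conclusion and \eqref{H1} give $g(t_{n+1})\le\eta_n+C_\gamma\kappa r_n^{1-\gamma}$ in $B(-r_{n+1}e_n,r_{n+1}/8)$. This disc contains $G_{n+1}$, so \eqref{H1} holds for $n+1$.

For $|y|\le7/2$ we have $\theta^{n+1}(y,0)=\theta^n(y_0+y/64,1)$, where $y_0=8(e_n-e_{n+1})=O(\delta)$. The first conclusion of Lemma \ref{local} therefore gives
\[
\|(1-S_j)\theta^{n+1}(0)\|_{L^2(B_3)}\le64\|(1-S_{j+6})\theta^n(1)\|_{L^2(B_2)}\le2^{-11}2^{-3j}.
\]
This proves \eqref{H2} for $n+1$ and completes the induction.

{\bf Step 7.} Conclusion. By \eqref{H1}, $\theta(-r_ne_n,t_n)\ge1-2\delta^2$ for every $n$. These points converge to $(0,t_*)$, where a classical solution is continuous and equal to zero. This contradiction proves Theorem \ref{main}. \qed

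\section{Appendix: Local propagation of regularity}
Fix $\varphi\in C_c^\infty(B_1)$ with integral one and with vanishing moments of orders $1$ to $7$. Let $S_j$ be convolution with $\varphi_j=4^j\varphi(2^j\cdot)$.

\begin{lemm}\label{local}
There are $j_0\ge1$ and $\eps_0>0$, independent of $\gamma\in(0,1)$, with the following property. Let $\theta\in C^1(\Rr^2\times[0,1])$ be supported in $|x|\le4$, with $|\theta|\le1$. Suppose that in $B_3\times[0,1]$
\[
\partial_t\theta+u\cdot\na\theta+\nu\La_0^\gamma\theta=F,\qquad u=\eps_1R_0^\perp\theta+V,\qquad\operatorname{div}V=0,
\]
where $0\le\eps_1,\nu\le\eps_0$, and $V,F$ are continuous, with norms at most $\eps_0$ in $L^\infty([0,1];C^8(B_3))$. Put $v_j=(1-S_j)\theta$. If $\|v_j(0)\|_{L^2(B_3)}\le2^{-3j}$ for all $j\ge j_0$, then
\[
\|v_j(1)\|_{L^2(B_2)}\le2\cdot2^{-3j}\quad(j\ge j_0),\qquad\inf_{B_1}\theta(1)\ge\inf_{B_2}\theta(0)-C_\gamma\nu-\sup|F| .
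\]
\end{lemm}
\begin{proof}
For real $s$, let $D_s=D_s(t)$ be the disc centered at $0$ with radius $\frac52-\frac t2+2^{-s/4}$. Choose $j_0$ so that, for $s\ge j_0-1$, we have $D_s\subset B_{11/4}$ and the radii of $D_s$ and $D_{s+1/8}$ differ by more than $10\cdot2^{-s/2}$. Constants below may depend on $j_0$. We prove by induction on $j\ge j_0$ that
\begin{equation}\label{ind}
\|v_j(t)\|_{L^2(D_j)}\le2\cdot2^{-3j}\qquad\text{for }0\le t\le1 .
\end{equation}
Assume \eqref{ind} for the indices $j_0\le i<j$, and put $h=2^{-j}$.

{\bf Step 1.} Consequences of the induction hypothesis. Let $R_i$ be the operator obtained by multiplying the kernel of $R_0^\perp$ by $1-\chi(2^{i/2}|x|)$. It has range $2^{-i/2}$ and is bounded on $L^2$, uniformly in $i$. The eighth derivatives of the remaining kernel have $L^1$ norm $O(2^{4i})$. By the moment conditions, we have pointwise in $B_{11/4}$
\begin{equation}\label{near}
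(1-S_i)u=\eps_1R_iv_i+O(\eps_02^{-4i})\qquad(i\ge j_0).
\end{equation}
Hence both $f=\theta$ and $f=u/\eps_0$ satisfy $\|(1-S_i)f\|_{L^2(D_{i+1/4})}\le C2^{-3i}$ for $j_0\le i<j$. Write $f=f^\flat+f^\sharp$ with $f^\flat=S_{j-1}f$. Summing the identities $S_{i+1}-S_i=S_{i+1}(1-S_i)-S_i(1-S_{i+1})$, we obtain on $D_{j-1/2}$
\begin{equation}\label{flat}
\begin{gathered}
\|f^\sharp\|_{L^2}\le Ch^3,\qquad\|f^\flat\|_{C^1}\le C,\qquad\|\na^2f^\flat\|_{L^\infty}+\|\na^3f^\flat\|_{L^2}\le Cj,\\
\|\na^4f^\flat\|_{L^2}\le Ch^{-1},\qquad\|\na^5f^\flat\|_{L^2}\le Ch^{-2}.
\end{gathered}
\end{equation}
For $j=j_0$ these bounds hold simply because $\|f\|_{L^2(B_3)}\le C$. On $D_{j-1/4}$ they imply
\begin{equation}\label{crude}
\|v_j\|_{L^2}\le Ch^3,\qquad|S_ju|\le C\eps_0 .
\end{equation}

{\bf Step 2.} The commutator. We have $\partial_tv_j+u\cdot\na v_j+\nu\La_0^\gamma v_j=\mathcal C(u,\theta)+(1-S_j)F$, where
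\[
\mathcal C(u,\theta)=S_j(u\cdot\na\theta)-u\cdot\na S_j\theta=\int\na\varphi_j(y)\cdot\big(u(x-y)-u(x)\big)\theta(x-y)\,dy .
\]
We claim that $\|\mathcal C(u,\theta)\|_{L^2(D_{j-1/4})}\le C\eps_0h^3$. By \eqref{flat}, the first expression gives this bound for $\mathcal C(u^\sharp,\theta^\flat)$. The second gives it for $\mathcal C(u^\flat,\theta^\sharp)$, and it bounds $\mathcal C(u^\sharp,\theta^\sharp)$ by $Ch^{-2}\|u^\sharp\|_{L^2}\|\theta^\sharp\|_{L^2}\le C\eps_0h^4$.

In $\mathcal C(u^\flat,\theta^\flat)$ we may replace $\theta^\flat(x-y)$ by $\theta^\flat(x-y)-\theta^\flat(x)$, because $\operatorname{div}u^\flat=0$. The product of the two increments vanishes to second order at $y=0$. Its Taylor polynomial of degree four in $y$ therefore integrates to zero against $\na\varphi_j$. For $|y|\le h$, its fifth derivatives in $y$ are bounded in $L_x^2$ by $C\eps_0(h\cdot h^{-2}+h^{-1}+j^2)\le C\eps_0h^{-1}$. The remainder thus contributes $C\eps_0h^3$, and the claim follows.

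{\bf Step 3.} The energy estimate. Let $\omega\in[0,1]$ be a smooth nonincreasing function of $|x|+t/2$ which equals $1$ on $D_j$ and vanishes outside $D_{j-1/8}$, with $|\na^2\omega|\le Ch^{-1/2}$. Then $\partial_t\omega=-\frac12|\na\omega|$. By Step 2 and \eqref{crude},
\begin{equation}\label{energy}
\frac d{dt}\int\omega v_j^2\le\int\Big(|u|-\frac12\Big)|\na\omega|v_j^2-2\nu\int\omega v_j\La_0^\gamma v_j+C\eps_0h^6 .
\end{equation}
We split the kernel of $\La_0^\gamma$ smoothly at distance $h^{1/2}$, and write $\La_0^\gamma v_j=\mathcal Lv_j+c'v_j-k*v_j$. Here $\mathcal L$ is the short range part, $k\ge0$ is the long range kernel, and $c'=\int k$. As in Step 1, $|k*v_j|\le Ch^{8-(8+\gamma)/2}\le Ch^3$. Moreover $2v_j\mathcal Lv_j\ge\mathcal L(v_j^2)$, as in \cite{CC}, and $|\mathcal L\omega|\le Ch^{(2-\gamma)/2}h^{-1/2}\le C$. So the dissipative term in \eqref{energy} is at most $C\eps_0h^6$.

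Next, $|u|\le C\eps_0+\eps_0|R_jv_j|$ on the support of $\omega$, by \eqref{near} and \eqref{crude}. Since $|v_j|\le C$, we have $|R_jv_j|v_j^2\le C(|R_jv_j|^2+v_j^2)$. The function $|\na\omega|$ varies by $O(1)$ over distances $O(h^{1/2})$. Applying the $L^2$ bound for $R_j$ on squares of side $h^{1/2}$, we get
\[
\int|\na\omega||R_jv_j|^2\le C\int|\na\omega|v_j^2+C\|v_j\|_{L^2(D_{j-1/4})}^2 .
\]
Altogether,
\[
\frac d{dt}\int\omega v_j^2\le\Big(C\eps_0-\frac12\Big)\int|\na\omega|v_j^2+C\eps_0h^6 .
\]
For small $\eps_0$ this gives $\int\omega v_j^2\le2h^6$, which proves \eqref{ind}.

{\bf Step 4.} Conclusion. Since $B_2\subset D_j$, the first assertion follows from \eqref{ind}. Letting $j\to\infty$ in \eqref{flat} gives $|\na\theta|\le C$ and $|u|\le C\eps_0\le\frac12$ in $B_2$. Hence $|\La_0^\gamma\theta|\le C_\gamma$ in $B_{3/2}$, and a backward trajectory starting in $B_1$ at time $1$ stays in $B_{3/2}$. Integrating the equation along such trajectories gives the second assertion.
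\end{proof}

\end{document}
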